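\documentclass[fleqn,leqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{corollary}[proposition]{Corollary}
\newtheorem{definition}[proposition]{Definition}
\newtheorem{remark}{Remark}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\CW}{\mathcal W}
\newcommand{\ve}{\varepsilon}
\newcommand{\wt}{\widetilde}
\newcommand{\Pois}{\operatorname{Pois}}
\newcommand{\step}[2]{\par\smallskip\noindent{\bf Step #1} {\em (#2)}\ }

\begin{document}

\title{Invasion by rare mutants in Fisher--Wright systems on $\Z^d$:\\
emergence, droplets and the rate of adaptation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study interacting Fisher--Wright diffusions on $\Z^d$ with fixed rates of migration, selection and resampling, and with mutation to a fitter type at rate $m\to0$. Dawson and Greven described this invasion in the mean-field limit. We find its scaling limit on the lattice for migration rates with tail $|i|^{-\beta}$, $\beta>2d$, $\beta\neq 2d+1$, and for all lighter tails.

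For $2d<\beta<2d+1$ the droplet of mutants grows like $t^{1/(\beta-2d)}$. It converges to a self-similar random set whose law depends only on $d$ and $\beta$, and which we construct from a Poisson process. For lighter tails the limit is a deterministic convex set. In both cases we obtain the emergence time with its exact constant and the limiting curve of the mutant density. Unlike in the mean-field system, the take-over lasts as long as the wait for it.

For an infinite hierarchy of fitness levels with bounded selection we determine the order of the rate of adaptation. For light tails and tournament selection the fitness distribution converges to that of polynuclear growth, and the rate of adaptation is asymptotic to an identified constant times $m^{1/(d+1)}$.
\end{abstract}

\noindent{\bf Keywords:} Stepping stone model, selection, rare mutation, long-range dispersal, scaling limit, branching-coalescing random walk, polynuclear growth.

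\tableofcontents

\section{The model and the results}

\subsection{Background and motivation}

A beneficial mutation must first survive genetic drift at the site where it appears. Migration must then carry it through the population. The geography decides how long this takes, and whether the population changes abruptly or gradually.

Dawson and Greven \cite{DG1} treated $N$ exchangeable sites with mutation rate of order $1/N$. There the mutants form a \emph{droplet} whose mass grows like a random multiple of $e^{\alpha t}$. They \emph{emerge}, that is, reach positive density, at time $\alpha^{-1}\log N$, and they fix in a further time of order one. The aim behind that work is a population on $\Z^2$ with an infinite hierarchy of fitness levels. In \cite{DG2} the lattice is replaced by a hierarchical group, and a mean-field limit is again taken. The authors name the resulting separation of scales as the restriction of their method. For the lattice $\Z$ they predict emergence at a time of order $\sqrt N$.

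In this paper we work on $\Z^d$ itself and let only the mutation rate tend to zero. Two different pictures arise, according to the tail of the migration rates.

\emph{Long-range migration.} Hallatschek and Fisher \cite{HF} predicted that with rates $|i|^{-\beta}$, $2d<\beta<2d+1$, a mutant spreads over a distance $t^{1/(\beta-2d)}$ in time $t$. Chatterjee and Dey \cite{CDe} proved this, up to factors $t^{o(1)}$, for long-range first-passage percolation, a model without resampling. To our knowledge no scaling limit was known even for that model. Our main result is such a limit for the Fisher--Wright system. The limit is random, so the random growth factor of \cite{DG1} has a counterpart on the lattice. It is also universal: selection, resampling and migration enter only through one explicit factor in the time scale. The closest result of this kind known to us is the scaling limit of the graph distance in critical long-range percolation \cite{DFH}, which is a different model with a different proof.

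\emph{Short-range migration.} Here the droplet has a deterministic shape, as Bramson and Griffeath \cite{BG} proved for the biased voter model. Work on recurrent mutation \cite{RC,DFL,FLS} has mostly used continuum models in which successful mutants spread as deterministic balls. For successive mutations, simulations and scaling arguments \cite{MH,OB,OK} suggest a rate of adaptation of order $m^{1/(d+1)}$, an analogy with polynuclear growth, and a Tracy--Widom fitness distribution in $d=1$. We derive these statements, for $m\to0$, from the diffusion system.

Our results have the following limits. They do not cover $\beta\le 2d$ or $\beta=2d+1$. With infinitely many levels the selection rates must be bounded, and the sharp statements need them to be equal. The Tracy--Widom law is obtained by letting first $m\to0$ and then time tend to infinity.

\subsection{The model and key functionals}

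Fix a selection rate $s>0$ and a resampling rate $\gamma>0$, and put
\[
\theta=2s/\gamma .
\]
The migration rates $a:\Z^d\to[0,\infty)$ are symmetric, $a(0)=0$, and their support generates $\Z^d$. With $|\cdot|$ the Euclidean norm, we assume one of the following.
\begin{itemize}
\item[(L)] $a(i)\sim c|i|^{-\beta}$ as $|i|\to\infty$, where $c>0$ and $2d<\beta<2d+1$.
\item[(S)] $a(i)=O(|i|^{-\beta})$ for some $\beta>2d+1$.
\end{itemize}
Put $\zeta=\beta-2d$ and $\chi=\zeta\wedge1$.

\smallskip\noindent{\bf Two types.} The frequency $x(i,t)\in[0,1]$ of the fitter type solves
\begin{equation}\label{sde}
\begin{split}
dx(i)={}&\sum_j a(j-i)(x(j)-x(i))\,dt+s\,x(i)(1-x(i))\,dt\\
&+m(1-x(i))\,dt+\sqrt{\gamma\,x(i)(1-x(i))}\,dB_i ,
\end{split}
\end{equation}
with independent Brownian motions $B_i$. Starting from $x\equiv0$, the \emph{mutant density} is $\rho_m(t)=E\,x(0,t)$.

\smallskip\noindent{\bf Infinitely many levels.} There are levels $0,1,2,\dots$, and each mutates to the next at rate $m$. Level $l'$ displaces level $l<l'$ at rate $s_{ll'}\in[s,s']$, where $s'<\infty$. Let $w_k(i,t)$ be the frequency of the levels below $k$, and let $x_k=w_{k+1}-w_k$. Then $w_k=0$ for $k\le0$. For $k\geq1$ we take any solution of
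\begin{equation}\label{sde2}
\begin{split}
dw_k(i)={}&\sum_j a(j-i)(w_k(j)-w_k(i))\,dt-\sum_{l<k\le l'}s_{ll'}x_l(i)x_{l'}(i)\,dt\\
&-m(w_k(i)-w_{k-1}(i))\,dt+dN_k(i),\qquad w_k(i,0)=1,
\end{split}
\end{equation}
where the $N_k(i)$ are continuous martingales with
\[
d\langle N_k(i),N_l(j)\rangle=\gamma1_{i=j}\big(w_{k\wedge l}(i)-w_k(i)w_l(i)\big)\,dt .
\]
The \emph{fitness distribution} is $\pi_m(t)=(E\,x_k(0,t))_{k\ge0}$, and $\bar k_m(t)$ is its mean. We speak of \emph{tournament selection} if $s_{ll'}\equiv s$. In that case $1-w_1$ solves \eqref{sde}.

\subsection{Statement of results}

\subsubsection{The limiting droplet}

In both cases the limit is described by a function $D:\R^d\to[0,\infty]$, the time at which the mutants reach a point. In case (S), $D$ is a deterministic norm depending on $a,s,\gamma$, defined in \eqref{norm}. In case (L) it is constructed as follows.

Let $\Pi$ be a Poisson process of \emph{links} $e=(y_e,z_e,\tau_e)\in\R^d\times\R^d\times(0,\infty)$ with intensity $|y-z|^{-\beta}dy\,dz\,d\tau$. A link leads from $y_e$ to $z_e$ after a wait $\tau_e$, and its length is $|e|=|z_e-y_e|$. A \emph{route} to $y$ is a sequence of $k\ge0$ distinct links $e_1,\dots,e_k$. Its \emph{waiting time} and \emph{walking length} are
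\[
\tau=\sum_{j=1}^k\tau_{e_j},\qquad G=\sum_{j=0}^{k}|y_{e_{j+1}}-z_{e_j}|,\qquad\text{where }z_{e_0}=0,\ y_{e_{k+1}}=y .
\]

\begin{definition}[Arrival times in case (L)]
Put $D_v(y)=\inf(\tau+G/v)$, the infimum being over all routes to $y$. Let $D(y)$ be the increasing limit of $D_v(y)$ as the walking speed $v$ decreases to $0$.
\end{definition}

In both cases put
\begin{equation}\label{Gamma}
\Gamma_u=\{y:D(y)\le u\},\qquad \CW=\int_0^1|\Gamma_u|\,du=\int(1-D(y))_+\,dy,
\end{equation}
where $|\Gamma_u|$ is Lebesgue measure. The law of $\Pi$ is invariant under $(y,z,\tau)\mapsto(\lambda y,\lambda z,\lambda^\zeta\tau)$. Hence in both cases $(\Gamma_{\lambda u})_{u\geq0}$ has the law of $(\lambda^{1/\chi}\Gamma_u)_{u\geq0}$.

The time scale belonging to a space scale $\ell$ is
\begin{equation}\label{T}
T(\ell)=\ell^\zeta/(\theta c)\quad\text{in case (L)},\qquad T(\ell)=\ell\quad\text{in case (S)}.
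\end{equation}

\subsubsection{Emergence, droplet growth and successive invasions}

{\bf Part 1: Emergence.} Let $T_m=T(\ell)$, where $\ell$ solves $m\theta\ell^dT(\ell)=1$. Thus
\[
T_m=\frac1{\theta c}\Big(\frac cm\Big)^{\frac{\beta-2d}{\beta-d}}\quad\text{in case (L)},\qquad
T_m=(\theta m)^{-\frac1{d+1}}\quad\text{in case (S)}.
\]

\begin{theorem}[Emergence and fixation]\label{T1}
For every $u\ge0$,
\[
\lim_{m\to0}\rho_m(uT_m)=1-E\exp\big(-u^{1+d/\chi}\,\CW\big).
\]
In case (S), $\CW=|\Gamma_1|/(d+1)$. In case (L), $\CW$ is a.s.\ positive, has finite mean and is not constant, and its law depends only on $d$ and $\beta$.
\end{theorem}

The limit increases continuously and strictly from $0$ to $1$, so emergence and fixation occupy the same time scale. For $d=1$ in case (S), the theorem confirms the prediction of \cite{DG1}.

\medskip\noindent{\bf Part 2: Droplet growth.}

\begin{theorem}[Scaling limit of the droplet]\label{T2}
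Let $m=0$ and let $x(\cdot,0)$ have finite support and total mass $x_0$. As $\ell\to\infty$,
\[
\ell^{-d}\sum_i x(i,T(\ell))\,\delta_{i/\ell}\ \Longrightarrow\ \xi\,1_{\Gamma_1}(y)\,dy
\]
in law, for the weak topology on finite measures. Here $\xi\in\{0,1\}$ is independent of $\Gamma_1$, and $P(\xi=1)=1-e^{-\theta x_0}$.
\end{theorem}

\noindent{\bf Part 3: Successive invasions.} In case (S) write $(r,y)\prec(r',y')$ if $D(y'-y)<r'-r$. Take a Poisson process of unit intensity on the cone $\{(r,y):r\le u,\ y\in\Gamma_r\}$, and let $H_u$ be the largest number of its points in a $\prec$-chain. This is the height at time $u$ of \emph{polynuclear growth} from a flat surface, with islands of shape $\Gamma_1$. By superadditivity, $g=\lim_u EH_u/u=\sup_u EH_u/u$ exists.

\begin{theorem}[Fitness distribution and rate of adaptation]\label{T3}\

(a) In both cases there is $C<\infty$ such that for all small $m$,
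\[
\frac1{C\,T_m}\le\liminf_{t\to\infty}\frac{\bar k_m(t)}t\le\limsup_{t\to\infty}\frac{\bar k_m(t)}t\le\frac C{T_m}.
\]

(b) Assume (S) and tournament selection. For every $u$, $\pi_m(uT_m)$ converges to the law of $H_u$ as $m\to0$. The limit $V(m)=\lim_t\bar k_m(t)/t$ exists, $0<g<\infty$, and
\[
V(m)\sim g\,(\theta m)^{1/(d+1)}\qquad\text{as }m\to0 .
\]
\end{theorem}

For $d=1$ we have $D(y)=|y|/v_0$, where $v_0$ is the speed of the invasion front, and the cone has area $v_0u^2$. With $\lambda=\sqrt{2v_0}\,u$, it is known \cite{BR,PS} that $EH_u\sim\lambda$ and that $2(H_u-\lambda)/\lambda^{1/3}$ converges to the GOE Tracy--Widom law $F_1$. This gives the following.

\begin{corollary}[Dimension one]
In Theorem \ref{T3}(b) with $d=1$, we have $g=\sqrt{2v_0}$ and $V(m)\sim2\sqrt{v_0sm/\gamma}$. For every $z\in\R$,
\[
\lim_{u\to\infty}\lim_{m\to0}\pi_m(uT_m)\big(\{k:k\le gu+\tfrac z2(gu)^{1/3}\}\big)=F_1(z).
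\]
\end{corollary}

\section{Duality}

\subsection{The dual process}

The dual \cite{SU,KN,AS} is a finite particle system $\eta$ on $\Z^d$. Each particle jumps by $i$ at rate $a(i)$ and gives birth at its own site at rate $s$. Each pair at a common site coalesces at rate $\gamma$. Unless stated otherwise, $\eta$ starts from one particle at $0$. We write $\eta_t(A)$ for the number of particles in $A$ and $|\eta_t|$ for the total number.

A \emph{line} follows a particle through time. It chooses the parent or the child at each birth, and it continues through coalescences. The \emph{family} of a particle consists of all later particles joined to it by a line. We use two facts throughout.
\begin{itemize}
\item[(F1)] The joint family of a set of particles chosen at a stopping time is a fresh copy of $\eta$ started from that set. Indeed, coalescence with an outside particle does not change the family. In particular, $\eta$ is monotone in its initial state.
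\item[(F2)] The line that always follows the parent is a random walk with rates $a$. The expected sum of a functional over all lines up to time $t$ is $e^{st}$ times its expectation for this walk.
\end{itemize}

Let $\eta^R$ be the system in which jumps longer than $R$ are suppressed. It dominates the set of particles of $\eta$ that are reached by lines without such jumps. Put
\[
\mu^R_t(i)=E\eta^R_t(i),\quad M^R(t)=E|\eta^R_t|,\quad \bar a_R=\sum_{|i|>R}a(i)\le CR^{d-\beta},
\]
and let $\sigma^R(i)$ be the first time at which $\eta^R$ has a particle at $i$. We omit the superscript when $R=\infty$. Families never die out, so $M$ is nondecreasing by (F1).

\subsection{The duality relations}

Mark every particle at rate $m$. Let $L_t$ be the largest number of marks on a line up to time $t$, and let $L'_t$ be the same quantity for birth rate $s'$.

\begin{lemma}[Moment duality]\label{dual}
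We have $1-\rho_m(t)=E\exp(-m\int_0^t|\eta_r|dr)$ and
\[
P(L_t\ge k)\le1-Ew_k(0,t)\le P(L'_t\ge k).
\]
If $m=0$, then $E[1-x(i,t)]=E\prod_j(1-x(j,0))^{\eta_t(j)}$, where $\eta$ starts from $i$.
\end{lemma}

\begin{proof}
Give the initial particle the label $k$. Children inherit labels, a mark lowers the label by one, and a coalescence keeps the smaller label. The smallest label at time $t$ is then $k-L_t$.

Apply It\^o's formula to $\prod_pw_{k_p}(i_p)$, where particle $p$ has site $i_p$ and label $k_p$. Migration, mutation and resampling give the generator terms for jumps, marks and coalescence. The selection drift of $w_k$ lies between $s'(w_k^2-w_k)$ and $s(w_k^2-w_k)$, which are the terms for births at rates $s'$ and $s$. So, for an independent dual, $r\mapsto E\prod_{p\in\eta_{t-r}}w_{k_p}(i_p,r)$ is nonincreasing for birth rate $s$ and nondecreasing for $s'$. All terms are integrable, since $|\eta|$ is dominated by a Yule process. Comparing $r=0$ with $r=t$ gives the inequalities. The same calculation for $1-x$ gives the two identities.
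\end{proof}

Let $\Pois(f)$ denote the configuration with, given $f$, independent Poisson$(f(i))$ numbers of particles. Athreya and Swart \cite[Theorem 1]{AS} proved that for $m=0$,
\begin{equation}\label{pois}
\eta_0\overset{d}=\Pois(\theta x(\cdot,0))\quad\text{implies}\quad\eta_t\overset{d}=\Pois(\theta x(\cdot,t)).
\end{equation}

\begin{lemma}[Poisson bounds]\label{PB}
The following hold uniformly in $t$ and $R\le\infty$.

(a) For each finite initial state there is $C$ such that $Ef(\eta^R_t)\le C\,Ef(\Pois(\theta))$ for all increasing $f\ge0$.

(b) $\mu^R_t(i)\le(1+\theta)P(\eta^R_t(i)>0)$.
\end{lemma}

\begin{proof}
For (a), use \eqref{pois} with $x(\cdot,0)$ the indicator of the initially occupied sites. The Poisson state dominates the given one with positive probability, and $x(\cdot,t)\le1$. For (b), use \eqref{pois} with $x(\cdot,0)=\kappa1_{\{0\}}$, together with $\theta x\le(1+\theta)(1-e^{-\theta x})$ for $x\in[0,1]$. Divide by $\theta\kappa$ and let $\kappa\to0$.
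\end{proof}

\section{Proof of results}

\subsection{Outline of the strategy}

All three theorems follow from a scaling limit for the dual, Proposition \ref{main}. Subsections \ref{s.up} and \ref{s.low} show that the dual covers distance $\ell$ in a time of order $\ell^\chi$, and that it fills the region it has reached with density $\theta$. In case (S), subadditivity then gives the limit.

In case (L) jumps of all lengths matter. We drive the jumps longer than $\ve\ell$ by the links of $\Pi$. The shorter jumps act like walking, at a speed of order $\ve^{1-\zeta}$ that is known only up to constants. The central point is that these constants do not matter. Subsection \ref{s.routes} shows that, for most scales $\ve$, deleting the links shorter than $\ve$ from a nearly optimal route costs a negligible amount of walking time. This makes the upper and lower bounds of Subsection \ref{s.conv} agree.

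Constants $C,c_0,c_1$ are positive and finite, and they may change from line to line.

\subsection{Upper bounds on the spread of the dual}\label{s.up}

\begin{lemma}[Speed of the truncated dual]\label{up}\

(a) For $R\ge1$ there are $v_R\le CR^{1-\chi}$ such that
\[
q^R(t,r):=P(\eta^R\text{ visits }\{|i|\ge r\}\text{ by time }t)\le4e^{-(r-v_Rt)/R}\qquad(t\geq0,\ r\in\R).
\]

(b) $M(t)\le C(1+t)^{d/\chi}$.

(c) For every $u$,
$\ \lim_{K\to\infty}\limsup_{\ell\to\infty}\sup_{t\le uT(\ell)}\ell^{-d}\sum_{|i|>K\ell}\mu_t(i)=0$.
\end{lemma}

\begin{proof}
(a) Put $v_R=v_*$ for $1\le R<2$ and $v_{2R}=(1+\delta_R)v_R$. Here $\delta_R=2^{1-\zeta}-1$ in case (L) and $\delta_R=R^{-(\zeta-1)/(d+1)}$ in case (S). Then $v_R\asymp v_*R^{1-\chi}$.

For $R<2$, reaching distance $r$ requires at least $r/R$ jumps on some line. The bound then follows from (F2) if $v_*$ is large.

Assume the bound for $R$. Since $q^R\le\sqrt{q^R}$, we have $q^R(t,r)\le2e^{-(r-v_{2R}t)/2R}$. Cut a line of $\eta^{2R}$ at its jumps longer than $R$. Count the successive jumps by their expected number, using (F1), and bound the last piece by $q^R$. Each such jump has length at most $2R$, so the triangle inequality gives
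\[
q^{2R}(t,r)\le2e^{-(r-v_{2R}t)/2R}\sum_{n\ge0}J^n,\qquad
J=e\,\bar a_R\int_0^\infty\sum_i\mu^R_t(i)\,e^{(|i|-v_{2R}t)/2R}\,dt .
\]
By Lemma \ref{PB}(b) and the induction hypothesis,
\begin{equation}\label{mu}
\mu^R_t(i)\le C\min\{1,e^{-(|i|-v_Rt)/R}\}.
\end{equation}
Hence
\[
J\le CR^{d-\beta}\int_0^\infty(R+v_Rt)^de^{-\delta_Rv_Rt/2R}dt\le\frac{CR^{1-\zeta}}{v_R\,\delta_R^{d+1}}\le\frac C{v_*},
\]
with $C$ independent of $R$ and $v_*$. For large $v_*$ we get $J\le1/2$, which proves the bound for $2R$.

(b) Cutting lines at their first jump longer than $R$ gives
\[
M(t)\le M^R(t)+\bar a_R\int_0^tM^R(r)M(t-r)\,dr .
\]
For $t\ge1$ take $R=Kt^{1/\chi}$. By \eqref{mu}, $M^R(r)\le CR^d$ for $r\le t$. The last term is therefore at most $CtR^{-\zeta}M(t)\le M(t)/2$ if $K$ is large. So $M(t)\le CR^d$.

(c) Take $R=\sqrt K\,\ell$. By (b), the particles reached by a line with a jump longer than $R$ have mean number at most $C\bar a_R\ell^{2d+\chi}\le CK^{(d-\beta)/2}\ell^d$. By \eqref{mu}, the other particles beyond $K\ell$ have mean number at most $CR^de^{-\sqrt K/2}$.
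\end{proof}

\subsection{Lower bounds: hitting times and local density}\label{s.low}

Part (a) below steers a dual particle towards its target, an idea from \cite{BG}.

\begin{lemma}[Hitting and filling]\label{low}
There is $R_0$ such that the following hold uniformly in $R_0\le R\le\infty$.

(a) $E\sigma^R(i)\le C|i|$.

(b) $\liminf_{R,t\to\infty}t^{-1}\int_0^t\mu^R_r(0)\,dr\ge\theta$.

(c) In case (L), $E\sigma^R(i)\le C(|i|^\zeta+R^{\zeta-1}|i|)$.
\end{lemma}

\begin{proof}
(a) Choose $R_0$ so that the jumps of length at most $R_0$ generate $\Z^d$. Since $\beta>d+1$, the rates $a$ have a finite moment of some order $p\in(1,2)$. Start a particle at $Z_0=i$. At time $n+1$, select a member of the family of the previously selected particle that is closest to $0$, and call its site $Z_{n+1}$.

Let $\hat\imath=i/|i|$. Among the displacements of the family members after unit time, let $\Delta$ minimize $\langle\Delta,\hat\imath\rangle$. By (F2), $E|\Delta|^p\le C$. The parental line has mean displacement zero. With probability bounded below, exactly one child is born, it makes one jump $j$ with $\langle j,\hat\imath\rangle\le-c_0$, and nothing else happens. Hence $E\langle\Delta,\hat\imath\rangle\le-c_1$.

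For $1\leq q\le p$, Taylor's formula gives
\[
|i+\Delta|^q\le|i|^q+q|i|^{q-1}\langle\Delta,\hat\imath\rangle+C|i|^{q-p}|\Delta|^p .
\]
With $q=1$, the drift of $|Z_n|$ is at most $-c_1/2$ outside a fixed ball. From inside that ball, $E|Z_1|\leq C$ and the family visits $0$ in unit time with probability bounded below. By symmetry this proves (a).

With $q=p$ and $Z_0=0$ we get $n^{-1}\sum_{j<n}E|Z_j|^{p-1}\le C$. Writing $B_K$ for the ball of radius $K$ about $0$, it follows that
\begin{equation}\label{tight}
\lim_{K\to\infty}\ \inf_{R\geq R_0,\,t\geq1}\ \frac1t\int_0^tP(\eta^R_r(B_K)>0)\,dr=1 .
\end{equation}

(b) Take a sequence $R,t\to\infty$ that realizes the lower limit. Let $x$ solve \eqref{sde} with $m=0$, with $a$ truncated at $R$, and with $x(\cdot,0)=\kappa1_{\{0\}}$. Along a subsequence, the law of $x(\cdot,r)$ averaged over $r\in[0,t]$ converges to a law $\nu$ on $[0,1]^{\Z^d}$. If $\mathcal G$ is the generator of the untruncated system with $m=0$, then $\nu(\mathcal Gf)=0$ for every polynomial $f$.

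A dual started at $i$ visits $j$ in bounded mean time and then contains a dual started at $j$. By Lemma \ref{dual}, $\nu(x(i))\ge\nu(x(j))$, so $\nu(x(i))$ does not depend on $i$. Now $f=x(i)$ shows that $x(i)\in\{0,1\}$ $\nu$-a.s. Then $f=x(i)(1-x(i))$ gives $\sum_ja(j-i)\nu(|x(j)-x(i)|)=0$. So $\nu$ is carried by the two states $x\equiv0$ and $x\equiv1$.

By \eqref{pois} and \eqref{tight},
\[
\nu(x\equiv1)\ge\lim_{K\to\infty}\nu\Big(1-\exp\Big(-\theta\sum_{i\in B_K}x(i)\Big)\Big)\ge1-e^{-\theta\kappa}.
\]
On the other hand $E\,x(0,r)\le\kappa\mu^R_r(0)$ by Lemma \ref{dual}. The lower limit in (b) is thus at least $(1-e^{-\theta\kappa})/\kappa$. Let $\kappa\to0$.

(c) Let $h(r)=\sup\{E\sigma^R(i):|i|\le r,\ R\ge2r\vee R_0\}$, which is finite by (a). Fix $\kappa\le1/4$ and let $r$ be large, depending on $\kappa$. For $|i|\le r$ put $B=B_{\kappa r}$ and
\[
t=4h(\kappa r)+\kappa^{-2d}r^\zeta .
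\]
The constants below do not depend on $\kappa$.

Each site of $B$ is visited by time $t/2$ with probability at least $1/2$. By (b), $I=\int_0^t\eta^R_u(B)\,du$ therefore has mean at least $c_0|B|t$. By Lemma \ref{PB}(a), $EI^2\le C|B|^2t^2$. The Paley--Zygmund inequality gives $P(I\ge c_0|B|t/2)\ge c_1$.

A particle in $B$ jumps into $i+B$ at rate at least $c_0(\kappa r)^dr^{-\beta}$. On the event just described, the compensator $\Lambda$ of the number of these jumps thus satisfies $\Lambda_t\ge c_0(\kappa r)^{2d}r^{-\beta}t\ge c_0$. The probability $p_1$ of such a jump by time $t$ is the mean of $\Lambda$ stopped at $t$ or at the first jump. So $p_1\ge c_0(c_1-p_1)$, and $p_1$ is bounded below.

If there is no such jump, wait until the family of the particle on the parental line returns to $0$, and try again. By (a), a trial together with the return has mean duration at most $Ct$. After a success, $i$ is reached in mean time at most $h(\kappa r)$. Wald's identity gives
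\[
h(r)\le C_*h(\kappa r)+C\kappa^{-2d}r^\zeta .
\]
Choose $\kappa$ with $C_*\kappa^\zeta\le1/2$ and iterate, to get $h(r)\le Cr^\zeta$ for $r\geq1$. For $|i|>R/2$, apply this to $O(|i|/R)$ successive steps of length at most $R/2$.
\end{proof}

\subsection{Routes in the Poisson process of links}\label{s.routes}

Assume (L). For a fixed constant $\Lambda<\infty$ define
\begin{equation}\label{Dbar}
\overline D_\ve(y)=\inf\big\{\tau+\Lambda\,\ve^{\zeta-1}\big(G+(k+1)\ve\big)\big\},
\end{equation}
where the infimum is over routes to $y$ all of whose $k$ links are longer than $\ve$. By Lemma \ref{low}(c), the second term bounds the time that the dual loses when it follows such a route.

\begin{lemma}[Removing short links]\label{routes}\

(a) Let $\varrho,A,b>0$. With probability at least $1-2e^{-b}$, every route whose links are all longer than $\varrho$ satisfies
\[
k\le AG/\varrho+CA^{-d}\sum_e\tau_e|e|^{-\zeta}+b .
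\]

(b) Almost surely, for all $y$,
$\ \limsup_{N\to\infty}N^{-1}\sum_{n=1}^N\overline D_{2^{-n}}(y)\le D(y)$.
\end{lemma}

The proof sums first-moment bounds over scales, in the manner of greedy lattice animals \cite{CGGK}.

\begin{proof}
(a) Sum the weights
\[
\prod_{j=1}^k\exp\big(1-A|y_{e_j}-z_{e_{j-1}}|/\varrho-A'\tau_{e_j}|e_j|^{-\zeta}\big)
\]
over all sequences of distinct links longer than $\varrho$. By Mecke's formula the mean of the sum is $\sum_{k\geq0}J^k$, where
\[
J=e\int e^{-A|y|/\varrho}dy\int_{|z|>\varrho}\frac{|z|^{\zeta-\beta}}{A'}\,dz=\frac{C_0}{A^dA'} .
\]
The powers of $\varrho$ cancel because $\zeta-\beta=-2d$. Take $A'=2C_0A^{-d}$ and apply Markov's inequality.

(b) Let $A_j=A_02^{-j(1-\zeta)/2d}$ for $j\ge0$, with $\sum_jA_j=1/2$. By a union bound there is a.s.\ a finite $U$ such that, for all $n\geq1$ and $j\ge0$, the conclusion of (a) holds with $\varrho=2^{-n-j}$, $A=A_j$ and $b=U+n+j$.

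Take any route, let $\ve=2^{-n}$, and put $S_\ve=\sum_e(|e|\wedge\ve)$. If we delete the links of length at most $\varrho=2^{-j}\ve$ and walk along them instead, the walking length becomes at most $G+S_\ve$. Hence
\[
\varrho\,\#\{e:|e|>\varrho\}\le A_j(G+S_\ve)+C\varrho A_j^{-d}\sum_{|e|>\varrho}\tau_e|e|^{-\zeta}+\varrho(U+n+j).
\]
Sum over $j\ge0$. The left side sums to at least $S_\ve$, and the first term on the right sums to $(G+S_\ve)/2$. For the second term,
\[
\sum_{j:\,\varrho<|e|}\varrho A_j^{-d}\le C\ve\min\{1,|e|/\ve\}^{(1+\zeta)/2}.
\]
With $\omega(r)=\min\{r^{-\zeta},r^{(1-\zeta)/2}\}$, we obtain for every route and every $n$
\begin{equation}\label{key}
\ve^{\zeta-1}S_\ve\le\ve^{\zeta-1}G+C\sum_e\tau_e\,\omega(|e|/\ve)+C\ve^\zeta(U+n).
\end{equation}

Suppose $D(y)<\infty$ and fix $N$. Since $D_v(y)\le D(y)$ for all $v$, there is a route to $y$ with $\tau\le D(y)+1/N$ and $G\le2^{-N}$. Deleting its links of length at most $\ve$ shows that
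\[
\overline D_\ve(y)\le\tau+\Lambda\ve^{\zeta-1}(G+S_\ve+\ve).
\]
Insert \eqref{key} and sum over $n\le N$. We have $\sum_n\omega(2^n|e|)\le C$ for every link, so the terms other than $\tau$ add up to at most $C(1+\tau+U)$. Divide by $N$.
\end{proof}

\subsection{Convergence of the dual}\label{s.conv}

Write $T=T(\ell)$. Partition $\Z^d$ into cubic \emph{cells} of side $\lfloor\sqrt\ell\rfloor$, and let $Q_y$ be the cell containing $\lfloor\ell y\rfloor$. The rescaled density is
\[
n_\ell(u,y)=\frac{\eta_{uT}(Q_y)}{\theta|Q_y|},\qquad\text{so that}\qquad\|n_\ell(u)\|_1=\frac{|\eta_{uT}|}{\theta\ell^d}.
\]

\begin{proposition}[Scaling limit of the dual]\label{main}
We have $E|\Gamma_1|<\infty$. For every finite nonempty initial state and every $t>0$ there are couplings such that, as $\ell\to\infty$,
\[
E\|n_\ell(t)-1_{\Gamma_t}\|_1+\int_0^tE\|n_\ell(u)-1_{\Gamma_u}\|_1\,du\longrightarrow0 .
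\]
\end{proposition}

\begin{proof}\
\step1{Reduction to two one-sided bounds}
By Lemma \ref{PB}(a), $E(n_\ell(u,y)-1)_+\le C|Q_y|^{-1/2}$. Together with Lemma \ref{up}(c), this gives
\begin{equation}\label{excess}
\sup_{u\le t}E\|(n_\ell(u)-1)_+\|_1\longrightarrow0 .
\end{equation}

Next let $\eta^R$ start from one particle in a cell $Q$, where $R\ge\ve\ell$ and $\ve>0$ is fixed. By Lemma \ref{low}(a),(c), each site of $Q$ is visited in mean time $o(T)$. Lemma \ref{low}(b) bounds the mean occupation from below, and Lemma \ref{PB}(a) bounds its upper deviations. Hence, for each $u$,
\begin{equation}\label{fill}
\int_0^u\frac{\eta^R_{rT}(Q)}{\theta|Q|}\,dr\longrightarrow u\quad\text{in }L^1,
\end{equation}
uniformly in the starting site. By monotonicity this holds uniformly for bounded $u$.

We shall prove, for all $u$ and $t$,
\begin{align}
&E\|(n_\ell(u)-1_{\Gamma_u})_+\|_1\longrightarrow0,\label{I}\\
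&\liminf_{\ell\to\infty}\int_0^tE\|n_\ell(u)\|_1\,du\ \ge\ E\int(t-D(y))_+\,dy=\int_0^tE|\Gamma_u|\,du .\label{II}
\end{align}
We need \eqref{II} only for one initial particle at $0$.

These two bounds suffice. By \eqref{II} and Lemma \ref{up}(b), $E|\Gamma_u|=u^{d/\chi}E|\Gamma_1|$ is finite. By \eqref{I}, \eqref{II} and dominated convergence, the integrals of $M(uT)/\theta\ell^d$ over $[0,t]$ converge to those of $E|\Gamma_u|$. Since $M$ is monotone, $M(uT)/\theta\ell^d\to E|\Gamma_u|$ for each $u$. Any nonempty initial state has mean size at least $M(uT)$, so
\[
E\|n_\ell(u)-1_{\Gamma_u}\|_1=2E\|(n_\ell(u)-1_{\Gamma_u})_+\|_1+E|\Gamma_u|-E\|n_\ell(u)\|_1\longrightarrow0 .
\]
The integrated statement follows by dominated convergence.

\step2{Case (S)}
We use the argument of Kesten and Hammersley \cite{H}. By (F1) and Lemma \ref{low}(a), $E\sigma(i)$ is symmetric, subadditive and $O(|i|)$. So there is a seminorm $D$ with
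\begin{equation}\label{norm}
E\sigma(i)=D(i)+o(|i|).
\end{equation}

To see that $D$ is a norm, take $R=t=\kappa|i|$. The probability of a jump longer than $R$ before time $t$ is at most $\bar a_RtM(t)\to0$. Without such a jump, $i$ is reached by time $t$ with probability at most $4e^{C-1/\kappa}$, by Lemma \ref{up}(a). For small $\kappa$ this gives $D(y)\ge\kappa|y|/2$.

Fix a large $K$ and write $i=nj+i'$, where $n=\lfloor|i|/K\rfloor$ and $|i'|\le\sqrt d\,n$. Only finitely many $j$ occur. By (F1), $\sigma(i)$ is dominated by the sum of $n$ independent copies of $\sigma(j)$ and a copy of $\sigma(i')$. The law of large numbers, followed by $K\to\infty$, gives $E(\sigma(i)-D(i))_+=o(|i|)$. With \eqref{norm} this yields
\[
E|\sigma(i)-D(i)|=o(|i|).
\]
If $D(y)>u$, then $En_\ell(u,y)\to0$ by Lemma \ref{PB}(b). Together with \eqref{excess} and Lemma \ref{up}(c), this proves \eqref{I}. Applying \eqref{fill} after the first visit to $\lfloor\ell y\rfloor$, and then Fatou's lemma, proves \eqref{II}.

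\step3{Case (L): coupling with the links}
Fix $\ve\in(0,1/2]$ and put $R=\ve\ell$. Let $\wt\eta$ be the system in which a jump longer than $R$ is replaced by a \emph{long birth}: the particle stays, and a child appears at the target site. Following only the child at long births gives a copy of $\eta$ inside $\wt\eta$. Following only the parent gives the \emph{short family} of a particle, which is a copy of $\eta^R$. Call the initial particles and the children of long births \emph{founders}. Every particle of $\wt\eta$ lies in the short family of some founder.

The two systems are close. Let $F_r(\xi)$ be the mean of $|\eta_r|$ started from $\xi$. For a particle $p$ of $\xi$, the difference $F_r(\xi)-F_r(\xi-p)$ is the mean number of particles at time $r$ that descend from $p$ alone. It decreases when particles are added to $\xi$, and its sum over $p$ is at most $F_r(\xi)$. So the generators satisfy $(\wt{\mathcal A}-\mathcal A)F_r\le\bar a_RF_r$. Differentiating $r\mapsto EF_{t-r}(\wt\eta_r)$ gives
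\begin{equation}\label{close}
E|\wt\eta_t|\le e^{\bar a_Rt}E|\eta_t|,\qquad\text{and}\qquad\bar a_RT\le C\ve^{d-\beta}\ell^{-d}.
\end{equation}
Thus the rescaled densities of $\wt\eta$ and $\eta$ differ by $o(1)$ in mean $L^1$ norm. From now on $n_\ell$ refers to $\wt\eta$. Both \eqref{excess} and Lemma \ref{up}(c) remain true for it. We measure time in units of $T$ and space in units of $\ell$.

Give the cell $Q_y$ the \emph{clock} $O(u,y)=\int_0^un_\ell(r,y)\,dr$. For $i\in\Z^d$ with $|i|>R$ put
\[
\phi(i)=\theta T\ell^da(i)\Big/\int_{\lfloor\ell z\rfloor=i}|z|^{-\beta}dz .
\]
By (L) and \eqref{T}, $\phi\to1$ uniformly as $\ell\to\infty$. A link $e\in\Pi$ with $i=\lfloor\ell(z_e-y_e)\rfloor$ and $|i|>R$ \emph{fires} when $\phi(i)O(u,y_e)$ reaches $\tau_e$. At that moment a uniformly chosen particle of $Q_{y_e}$ has a long birth with displacement $i$. All other transitions use randomness independent of $\Pi$.

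With this rule, a cell $Q$ produces displacement $i$ at rate $Ta(i)\wt\eta(Q)$. So this is the random time change construction \cite[Chapter 6]{EK} of $\wt\eta$. Given $\Pi$ and the past, the short family of each founder is a copy of $\eta^R$.

\step4{Case (L): proof of \eqref{I}}
Let $\mathcal N$ be the number of founders up to time $u$. By \eqref{close} and Lemma \ref{up}(b), $E\mathcal N\le C\ve^{d-\beta}$ for large $\ell$. Put $b=\log^2(1/\ve)$. We use three events, each of which has probability tending to one as $\ell\to\infty$ and then $\ve\to0$.
\begin{itemize}
\item[(i)] At every age $r$, each of these $\mathcal N$ short families lies within distance $C\ve^{1-\zeta}r+b\ve$ of its birthplace.

Indeed, apply Lemma \ref{up}(a) at the unscaled times $jR/v_R$ and distances $(2j+b-2)R$, $j\ge1$. One family fails with probability at most $Ce^{-b}$, and $\ve^{d-\beta}e^{-b}\to0$.

\item[(ii)] No link fires by time $u$ from a cell whose excess $X(r,y)=\int_0^r(n_\ell(r',y)-1)_+dr'$ is at that moment larger than $\kappa_\ell$. Here $\kappa_\ell\to0$ slowly.

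Indeed, since $O\le u+X$, the mean number of such firings is at most
\[
C\ve^{d-\beta}E\!\int\! O(u,y)1_{X(u,y)>\kappa_\ell}\,dy\le C\ve^{d-\beta}\Big(1+\frac u{\kappa_\ell}\Big)E\!\int\! X(u,y)\,dy,
\]
which tends to zero by \eqref{excess}.

\item[(iii)] The conclusion of Lemma \ref{routes}(a) holds with $\varrho=\ve/2$, $A=1/8b$ and this $b$.
\end{itemize}

Suppose these events occur and $n_\ell(u,y)>0$. A particle in $Q_y$ lies in the short family of a founder. If this founder is not initial, take the link $e$ that created it. Then take the first particle that ever visited $Q_{y_e}$, and repeat with that particle. The firing times strictly decrease, so we obtain a route to $y$ with $k\le\mathcal N$ links, all longer than $\ve/2$.

By (ii), $\tau_e$ is at most $o(1)$ plus the time between the first visit to $Q_{y_e}$ and the firing of $e$. These time intervals, and the intervals during which the short families were followed, are disjoint. Using (i), we get
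\[
\tau\le u+o(1),\qquad G\le C\ve^{1-\zeta}+(k+1)b\ve+o(1).
\]
The error terms vanish in probability as $\ell\to\infty$, uniformly in $y$, because $\mathcal N$ is tight.

Now (iii) gives $k\le(k+1)/4+Cb^d\ve^{-\zeta}$. Hence $G\le Cb^{d+1}\ve^{1-\zeta}$, which tends to zero with $\ve$. So for any fixed $v,\kappa>0$, with probability tending to one, $n_\ell(u,\cdot)$ vanishes outside $\{D_v\le u+\kappa\}$. These sets decrease to $\Gamma_u$ as $v,\kappa\downarrow0$. Using \eqref{excess} on a large ball and Lemma \ref{up}(c) outside it, we conclude that
\[
\lim_{\ve\to0}\limsup_{\ell\to\infty}E\|(n_\ell(u)-1_{\Gamma_u})_+\|_1=0 .
\]
The same holds after integration over $u\leq t$. Letting $\ve=\ve(\ell)\to0$ slowly gives couplings for which \eqref{I} holds at the given time and in integrated form, as needed in Step 1.

\step5{Case (L): proof of \eqref{II}}
Fix $\ve$ and $y$, and condition on $\Pi$. Take a route $e_1,\dots,e_k$ to $y$ with all links longer than $\ve$. For large $\ell$, all of them take part in the construction of Step 3. Let $f_j$ be the firing time of $e_j$, with $f_0=0$. Let $\sigma_j$ be the time which the short family founded at time $f_j$ needs to reach $Q_{y_{e_{j+1}}}$. By Lemma \ref{low}(c), there is a constant $\Lambda$, independent of $\ve$, such that
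\[
E\Big[\sum_{j=0}^k\sigma_j\Big|\Pi\Big]\le\Lambda\ve^{\zeta-1}(G+(k+1)\ve)+o(1).
\]
By \eqref{fill}, from time $f_j+\sigma_j$ on this family alone advances the clock of that cell at asymptotically unit speed. Therefore $f_{j+1}\le f_j+\sigma_j+\tau_{e_{j+1}}+o(1)$ in probability for $j<k$, and
\[
O(t,y)\ge\Big(t-\tau-\sum_j\sigma_j\Big)_+-o(1)\quad\text{in probability.}
\]
Taking conditional means and optimizing over the route gives
\[
\liminf_{\ell\to\infty}E[O(t,y)|\Pi]\ge(t-\overline D_\ve(y))_+ .
\]
By Fatou's lemma and \eqref{close}, the left side of \eqref{II} is at least $E\int(t-\overline D_\ve(y))_+dy$. That left side does not depend on $\ve$. Average over $\ve=2^{-1},\dots,2^{-N}$ and use the convexity of $(t-\cdot)_+$. Lemma \ref{routes}(b) and Fatou's lemma now give \eqref{II}.
\end{proof}

\begin{remark}
The proof also applies, with $\theta=1$, to the set of occupied sites in first-passage percolation with independent exponential passage times of rates $a(j-i)$. In its graphical construction (F1) holds, and a branching random walk gives the starting case of Lemma \ref{up}(a). Lemma \ref{PB} and Lemma \ref{low}(a),(b) reduce to the fact that an occupied site holds one particle forever, and $\wt\eta=\eta$. So under (L) the occupied set at time $t$, scaled by $(ct)^{-1/\zeta}$, converges to $\Gamma_1$ as a measure. This is a scaling limit for the superlinear regime of \cite{CDe}.
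\end{remark}

\subsection{Emergence and droplet growth: proofs of Theorems \ref{T1} and \ref{T2}}

\begin{proof}[Proof of Theorem \ref{T1}]
Since $m\theta\ell^dT_m=1$, Proposition \ref{main} and scaling give
\[
m\int_0^{uT_m}|\eta_r|\,dr=\int_0^u\|n_\ell(r)\|_1\,dr\ \Longrightarrow\ \int_0^u|\Gamma_r|\,dr\overset d=u^{1+d/\chi}\CW .
\]
Lemma \ref{dual} gives the limit of $\rho_m$. The mean of $\CW$ is finite by the proposition. It remains to show that in case (L), $\CW$ is positive and not constant.

By Lemma \ref{low}(c) and \eqref{fill}, $\liminf_\ell E\int_0^1n_\ell(u,y)du\ge1-C|y|^\zeta$. So the average of $E(1-D(y))_+$ over $|y|\le\kappa$ is at least $1-C\kappa^\zeta$. Hence $P(\CW=0)\le C\kappa^\zeta$ for all $\kappa$, and $\CW>0$ a.s. By scaling, $|\Gamma_u|>0$ a.s.\ for all $u>0$.

Suppose $\CW$ were constant. By Mecke's formula, for almost every $(y,z,\tau)$, adding this link would a.s.\ leave $\CW$ unchanged. Choose $y$ from a set of positive measure on which $P(D(y)\le1/4)\ge p_0>0$, and take $\tau<1/4$. Let $\Gamma^z_u$ be defined like $\Gamma_u$, but with routes starting at $z$. If $D(y)\le1/4$, the new link makes $D\le3/4$ on $\Gamma^z_{1/4}$.

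Choose $K$ and $\kappa>0$ such that $|\Gamma^z_{1/4}\cap(z+B_K)|>\kappa$ with probability at least $1-p_0/3$. This probability does not depend on $z$. Since $E|\Gamma_1|<\infty$, for all large $|z|$ we also have $|\Gamma_1\cap(z+B_K)|<\kappa$ with probability at least $1-p_0/3$. So the new link increases $\CW$ with probability at least $p_0/3$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T2}]
Start $\eta$ from $\Pois(\theta x(\cdot,0))$. This state is empty with probability $e^{-\theta x_0}$, and otherwise Proposition \ref{main} applies to it. Hence $(\theta\ell^d)^{-1}\sum_i\eta_T(i)\delta_{i/\ell}$ converges in law to $\xi1_{\Gamma_1}(y)dy$.

By \eqref{pois} we may take $\eta_T=\Pois(\theta x(\cdot,T))$. For bounded $f$, the integrals of $f$ against this measure and against the measure in the theorem then differ in mean square by at most $\|f\|_\infty^2E|\eta_T|/(\theta\ell^d)^2$. This tends to zero.
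\end{proof}

\subsection{Successive invasions: proof of Theorem \ref{T3}}

By Lemma \ref{dual}, $EL_t\le\bar k_m(t)\le EL'_t$. For tournament selection, $\pi_m(t)$ is the law of $L_t$. By (F1), $EL_t$ is superadditive, so $V=\lim_tEL_t/t=\sup_tEL_t/t$ exists.

\step1{A first-moment bound, and part (a)}
For $k\ge1$ and $\lambda>0$ put
\[
Z_k(\lambda)=m\int_0^\infty e^{-\lambda r/T_m}E\big[\,|\eta_r|\,;L_r\ge k-1\big]\,dr .
\]
If $L_t\ge nk$, take the marks numbered $k,2k,\dots,nk$ on an optimal line. Each is the $k$-th mark on a line starting from its predecessor. Counting such sequences with (F1) gives $P(L_t\ge nk)\le e^{\lambda t/T_m}Z_k(\lambda)^n$. Therefore
\begin{equation}\label{V}
T_mV\le\frac{k\lambda}{\log(1/Z_k(\lambda))}\qquad\text{whenever }Z_k(\lambda)<1 .
\end{equation}

The product $mT_m^{1+d/\chi}$ does not depend on $m$. So Lemma \ref{up}(b) gives $Z_1(\lambda)\le1/e$ for a large fixed $\lambda$ and all small $m$, and $T_mV\le\lambda$. Conversely, $T_mV\ge P(L_{T_m}\ge1)=\rho_m(T_m)$, which is bounded below by Theorem \ref{T1}. Replacing $s$ by $s'$ changes $T_m$ by a constant factor. This proves (a).

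\step2{Convergence to polynuclear growth}
Assume (S), and rescale space and time by $\ell=T_m$. Given the lines of the dual, the marks up to time $u$ form a Poisson process. Its intensity measure $\nu_m$, averaged over cells, is $n_\ell(r,y)\,dr\,dy$. By Proposition \ref{main}, $\nu_m$ converges weakly, in probability and in mean, to Lebesgue measure on the cone. So the marks converge to the Poisson process that defines $H_u$.

It remains to show that, with probability tending to one, two marks lie on a common line exactly when they are comparable for $\prec$. We may discard the marks outside a fixed bounded neighbourhood of the cone, since their mean number tends to zero. Let $I$ be the Lebesgue measure of the set of pairs $p\prec p'$ in the cone.

By (F1), the pairs of marks on a common line have mean measure $E\nu_m(dp)\,E\nu_m(dp'-p)$. So the mean number of such pairs with $p\prec p'$ tends to $I$, and the mean number of the other such pairs tends to $0$.

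The mean number of all pairs of marks with $p\prec p'$ is $E\iint1_{p\prec p'}\,\nu_m(dp)\nu_m(dp')$. It also tends to $I$, because Lemma \ref{PB}(a) bounds all moments of $\nu_m$ on bounded sets. Hence the mean number of pairs on which the two relations disagree tends to zero, and $L_{uT_m}\Rightarrow H_u$.

\step3{The rate of adaptation}
By Step 2 and Fatou's lemma, $\liminf_{m\to0}T_mV\ge EH_u/u$ for every $u$. So $\liminf T_mV\ge g>0$, and $g<\infty$ by (a).

For the upper bound, Step 2, Proposition \ref{main} and dominated convergence give
\[
\lim_{m\to0}Z_k(\lambda)=|\Gamma_1|\int_0^\infty e^{-\lambda u}u^dP(H_u\ge k-1)\,du .
\]
The length of a longest chain among independent points is a configuration function in the sense of \cite{BLM}. The concentration inequality proved there, applied to binomial approximations of the Poisson process, gives
\[
P(H_u\ge EH_u+z)\le\exp\big(-z^2/(2EH_u+2z/3)\big),\qquad z>0.
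\]
Let $g'>g$. Since $EH_u\le gu$, there is $c_0>0$ such that $P(H_{k/g'}\ge k-1)\le e^{-c_0k}$ for large $k$. Take $\lambda=c_0g'$ and split the integral at $u=k/g'$. This gives $\lim_mZ_k(\lambda)\le Ck^{d+1}e^{-c_0k}$. By \eqref{V},
\[
\limsup_{m\to0}T_mV\le\frac{c_0g'k}{c_0k-O(\log k)} .
\]
Let $k\to\infty$ and then $g'\downarrow g$. This proves (b). \hfill$\square$

\end{document}
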